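\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tin}{\theta^{\mathrm{in}}}
\newcommand{\tc}{\theta^{\mathrm{c}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\interior}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title[Approximating the Circumcenter in Inverse Optimization]{Approximating the Circumcenter in Inverse Optimization: Fourth-Root Threshold and Optimality of the Incenter}
\author{Claude}
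\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In Inverse Optimization (IO), the cost vectors that explain a dataset form a cone in $\R^p$, and the circumcenter of this cone minimizes the worst-case regret. Zattoni Scroccaro, Atasoy and Mohajerin Esfahani (2023) proved that evaluating the circumcenter objective is NP-hard and proposed the incenter as a tractable substitute. We determine how well the circumcenter problem can be approximated. For a cone with polynomially many facets, a linear program estimates the objective and its optimal value within a factor $O((p\log p)^{1/4})$, whereas a factor $p^{1/4-\varepsilon}$ is NP-hard for every $\varepsilon>0$. The same threshold holds for Euclidean norm maximization, the diameter and the circumradius of a polytope given by linear inequalities. For the problem of finding a center, we show that the incenter has the best guarantee available in polynomial time. If the optimal angle is at most $\alpha$, the incenter attains $\min\{2\alpha,\pi/2\}$, and for no fixed $\alpha\in(0,\pi/2)$ can this be lowered by a constant unless $\mathrm{NP}=\mathrm{RP}$. Both lower bounds come from one elementary construction, which does not use the PCP theorem.
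\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Inverse Optimization (IO) infers an objective function from decisions that are known to be optimal for it \cite{ahuja,chan}. Suppose, for example, that we record which route a driver takes on each of many days. Every record says that one route was no more costly than its alternatives. If the cost is linear in $p$ known features, each comparison is a homogeneous linear inequality on the unknown cost vector, so the data confine this vector to a cone $\C\subset\R^p$. Two questions follow: which vector should the learner act on, and how much uncertainty is left?

Besbes, Fonseca and Lobel \cite{besbes} answer both in terms of the narrowest circular cone containing $\C$. Its axis, the \emph{circumcenter}, is the cost vector with the smallest worst-case regret, and its aperture, the \emph{uncertainty angle}, determines that regret. Zattoni Scroccaro, Atasoy and Mohajerin Esfahani \cite[Theorem 3.2]{source} show that the inner maximization in the definition of the circumcenter is NP-hard. They propose to use the \emph{incenter} of $\C$ instead, which solves a convex program. Later work has established tight generalization bounds for the incenter \cite{fatemi} and optimal regret bounds for online IO \cite{sakaue,gupta}. These results do not say how well the circumcenter or the uncertainty angle can be approximated.

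The closest results come from computational convexity. For a polytope in $\R^p$ given by $m$ inequalities, it is NP-hard to compute the maximum Euclidean norm, the diameter or the circumradius \cite{bodlaender,gritzmann}; see \cite{knauer} for the parameterized complexity. Brieden \cite{brieden} excludes every constant approximation factor unless $\mathrm{P}=\mathrm{NP}$. On the algorithmic side, Brieden, Gritzmann, Kannan, Klee, Lov\'asz and Simonovits \cite{bgkkls} obtain the factor $O(\sqrt{p/\log p})$ and prove that it is optimal for convex bodies given by an oracle. For polytopes symmetric about the origin, Nemirovski, Roos and Terlaky \cite{nrt} obtain $O(\sqrt{\log m})$. For general polytopes, we know of no earlier algorithm with an exponent below $1/2$ and no earlier lower bound with a positive exponent. Concerning centers, Xia, Yang and Wang \cite{xia} prove NP-hardness of the smallest ball enclosing an intersection of balls. Our contributions are the following.

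\begin{enumerate}[(i)]
\item \textbf{(Fourth-root approximation)} We estimate the circumcenter objective and the uncertainty angle within a factor $O((p\log(m+p))^{1/4})$ by linear programming (Theorem~\ref{theo:threshold}(i), Proposition~\ref{prop:LP}).

\item \textbf{(Matching NP-hardness)} We strengthen \cite[Theorem 3.2]{source} from exact evaluation to approximation within $p^{1/4-\varepsilon}$, under the same assumption $\mathrm{P}\ne\mathrm{NP}$ (Theorem~\ref{theo:threshold}(ii)). Both bounds also apply to the three polytope problems above, and so improve on \cite{bgkkls} and \cite{brieden} for polytopes with polynomially many facets.

\item \textbf{(Optimality of the incenter)} Unless $\mathrm{NP}=\mathrm{RP}$, no polynomial-time algorithm has a better worst-case guarantee than the incenter, at any fixed level of uncertainty (Theorem~\ref{theo:incenter}). In particular, the best approximation ratio for finding a circumcenter is exactly $2$ (Corollary~\ref{coro:two}).

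\item \textbf{(Locally certified fingerprints)} The lower bounds rest on a family of about $Q$ linear hash functions with $Q$ values and collision probability close to $1/Q$, whose analysis can be carried out inside a linear program of polynomial size (Lemma~\ref{lemma:distance}).
\end{enumerate}

Section~\ref{sec:problem} sets up the problem. Sections~\ref{sec:angle} and~\ref{sec:incenter} state the results on the uncertainty angle and on the incenter. Section~\ref{sec:hard} constructs the hard instances, and Section~\ref{sec:discussion} lists what remains open. The proofs are collected in Appendix~\ref{app:proofs}.

\textbf{Notation.} We write $[N]=\{1,\ldots,N\}$, $\|\cdot\|$ for the Euclidean norm (the operator norm for matrices), $\|\cdot\|_F$ for the Frobenius norm, and $e_1$ for the first coordinate vector. The angle $a(\theta,\tilde\theta)\in[0,\pi]$ between nonzero vectors satisfies the triangle inequality. For a compact set $P$, let $R(P)\coloneqq\max_{y\in P}\|y\|$. A \emph{$\gamma$-estimate} of a number $r\ge0$ is a number in $[r,\gamma r]$. The field with $q$ elements is $\F_q$. Inputs and outputs of algorithms are rational, and running times refer to the Turing model.

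\section{Problem Description}\label{sec:problem}

We use the model of \cite{source}. Given a signal $s$, an expert minimizes $\inner{\theta^\star}{\phi(s,x)}$ over $x\in\mathbb{X}(s)$, where the feature map $\phi$ is known and $\theta^\star\in\R^p$ is not. We observe signal-response pairs $\{(\hat s_i,\hat x_i)\}_{i=1}^N$, and each set $\mathbb{X}(\hat s_i)$ is given as a finite list.

\begin{definition}[Consistent cost vectors]
Let $c_1,\ldots,c_m$ be the nonzero vectors of the form $\phi(\hat s_i,\hat x_i)-\phi(\hat s_i,x)$ with $i\in[N]$ and $x\in\mathbb{X}(\hat s_i)$. The cone of \emph{consistent cost vectors} is
\begin{equation}\label{eq:cone}
\C\coloneqq\{\theta\in\R^p:\inner{\theta}{c_j}\le0\ \ \forall j\in[m]\}.
\end{equation}
\end{definition}

We assume throughout that $p\ge2$, $m\ge1$ and $\interior(\C)\neq\emptyset$. Every cone \eqref{eq:cone} comes from a dataset of binary choices: take $\phi(s,x)=x$, $\mathbb{X}(\hat s_j)=\{0,c_j\}$ and $\hat x_j=c_j$. We may therefore regard $c_1,\ldots,c_m$ as the input.

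\begin{definition}[Circumcenter and uncertainty angle \cite{besbes}]
For $\theta\ne0$, let
\[
\rho(\theta)\coloneqq\max_{\tilde\theta\in\C\setminus\{0\}}a(\theta,\tilde\theta).
\]
The \emph{uncertainty angle} is $\alpha(\C)\coloneqq\min_{\theta\ne0}\rho(\theta)$, and a minimizer $\tc$ is a \emph{circumcenter}.
\end{definition}

Any two nonzero vectors of $\C$ are within angle $\alpha(\C)$ of $\tc$. Hence
\begin{equation}\label{eq:two}
\alpha(\C)\le\rho(\theta)\le2\alpha(\C)\qquad\forall\theta\in\C\setminus\{0\}.
\end{equation}
This is the familiar factor-two bound for interpolatory algorithms \cite{traub}.

The \emph{incenter} $\tin$ is the unit vector of $\C$ whose angle to the boundary of $\C$ is largest. By \cite[Corollary 3.6]{source}, it is the normalization of the unique solution of
\begin{equation}\label{eq:incenter}
\min_\theta\ \|\theta\|\quad\text{s.t.}\quad\inner{\theta}{c_j}+\|c_j\|\le0\quad\forall j\in[m].
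\end{equation}

Angles translate into regret as follows. Suppose that we act on $\theta$, while an adversary picks a unit vector $\theta^\star\in\C$, a new feasible set of diameter at most $1$, and $1$-Lipschitz features. By \cite[Lemma 1]{besbes}, the worst-case regret is
\[
W(\theta)\coloneqq\sin\big(\min\{\rho(\theta),\pi/2\}\big).
\]

\section{Approximating the Uncertainty Angle}\label{sec:angle}

\subsection{The threshold}

Our main result identifies the exponent of $p$ at which the circumcenter problem becomes tractable.

\begin{theorem}[Fourth-root threshold]\label{theo:threshold}
Consider the problem of estimating $\alpha(\C)$, or of estimating $\rho(\theta)$ for a given $\theta\ne0$.
\begin{enumerate}[(i)]
\item An $O\big((p\log(m+p))^{1/4}\big)$-estimate can be computed in deterministic polynomial time.
\item For every fixed $\varepsilon\in(0,1/4)$, computing a $p^{1/4-\varepsilon}$-estimate is NP-hard. This holds even if $m$ is bounded by a polynomial in $p$ and $\theta=e_1\in\interior(\C)$.
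\end{enumerate}
The same two bounds hold for $R(P)$, for the diameter and for the circumradius of a nonempty polytope $P\subset\R^p$ given by $m$ linear inequalities.
\end{theorem}

Thus, for maximizing $\|y\|^2$ over a polytope with polynomially many facets, the threshold exponent is $1/2$. The reduction behind (ii) is deterministic and is described in Section~\ref{sec:hard}.

\subsection{A linear programming relaxation}

Let $P=\{y\in\R^p:\inner{A_j}{y}\le b_j\ \forall j\in[m]\}$. Multiplying the constraints in pairs and replacing $yy^\top$ by a symmetric matrix $Y$ gives
\begin{equation}\label{eq:LP}
\begin{aligned}
\mathrm{LP}(P)\coloneqq\max_{y,\,Y=Y^\top}\quad&\Tr(Y)\\
\text{s.t.}\quad&b_ib_j-b_i\inner{A_j}{y}-b_j\inner{A_i}{y}+\inner{A_i}{YA_j}\ge0\quad\forall i,j\in[m]\\
&y\in P.
\end{aligned}
\end{equation}
This is the first level of the reformulation-linearization technique \cite{sherali-adams,sherali-tuncbilek}. Our contribution is the following bound on its gap.

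\begin{proposition}[Relaxation gap]\label{prop:LP}
If $P$ is nonempty and bounded, then
\[
R(P)^2\le\mathrm{LP}(P)\le9\sqrt{p\ln(13m)}\;R(P)^2.
\]
\end{proposition}

The proof rounds with a random sign vector, as in \cite{nrt}. The difference is that the signs are multiplied by the matrix $Y-yy^\top$ itself, not by its square root. For this choice the product constraints control every facet, and $P$ need not be symmetric.

\begin{remark}[Comparison with the oracle model]
Proposition~\ref{prop:LP} does not conflict with the lower bound $\Omega(\sqrt{p/\log p})$ of \cite{bgkkls}. That bound concerns bodies accessed through an oracle, whereas \eqref{eq:LP} uses the list of inequalities.
\end{remark}

\section{Optimality of the Incenter}\label{sec:incenter}

A learner may want a good cost vector without needing to know how good it is. By \eqref{eq:two}, this is a much easier task than estimating $\alpha(\C)$. The next theorem gives its exact limit.

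\begin{theorem}[Optimality of incenter]\label{theo:incenter}
\leavevmode
\begin{enumerate}[(i)]
\item The incenter satisfies $\rho(\tin)\le\min\{2\alpha(\C),\pi/2\}$.
\item Fix $\bar\alpha\in(0,\pi/2)$ and $\varepsilon>0$. Suppose that a randomized polynomial-time algorithm, on every input with $\alpha(\C)\le\bar\alpha$, returns with probability at least $2/3$ a vector $\theta\ne0$ such that
\[
\rho(\theta)\le\min\{2\bar\alpha,\pi/2\}-\varepsilon.
\]
Then $\mathrm{NP}=\mathrm{RP}$.
\end{enumerate}
\end{theorem}

Part (i) is elementary. It only uses that the incenter lies in both $\C$ and its dual cone; see \cite{henrion} for the duality between centers of cones. The new statement is (ii), in which the algorithm is also allowed to return vectors outside $\C$.

\begin{corollary}[Factor two is optimal]\label{coro:two}
We have $\rho(\tin)\le2\rho(\tc)$ and $W(\tin)\le2W(\tc)$. Unless $\mathrm{NP}=\mathrm{RP}$, no randomized polynomial-time algorithm finds a vector that satisfies either inequality with a constant smaller than $2$.
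\end{corollary}

\begin{remark}[Price of tractability]
Take $\bar\alpha=\pi/4$. Then the data determine a cost vector with worst-case regret at most $1/\sqrt2$. Unless $\mathrm{NP}=\mathrm{RP}$, no efficient algorithm always finds one with worst-case regret at most $0.99$, although every nonzero vector achieves $1$.
\end{remark}

\section{Hard Instances: Locally Certified Fingerprints}\label{sec:hard}

Let $\Phi$ be a 3-CNF formula with at most $\ell$ variables and at most $\ell$ clauses. We build a polytope whose long vectors encode satisfying assignments of $\Phi$. Fix an even integer $K\ge8$ and set
\[
h\coloneqq\lceil(\log_2\ell)^{1/3}\rceil,\qquad d\coloneqq\lceil\log_h\ell\rceil,\qquad n\coloneqq h^d,\qquad T\coloneqq Kd.
\]
Let $q$ be a prime with $h^K\le q\le2h^K$, and let $Q\coloneqq q^T$. Since $T=\Theta(\log\ell/\log\log\ell)$, we may take $\ell$ so large that $h\ge4^K$ and $h^2\le T\le h^3$. Then
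\begin{equation}\label{eq:parameters}
\ell\le n\le h\ell,\qquad 4^T\le n,\qquad n^{K^2}\le Q\le n^{K^2+1}.
\end{equation}
In particular, $Q$ is polynomial in $\ell$. It is also a perfect square.

\subsection{Fingerprints}

Index the coordinates of $z\in\F_q^n$ by the leaves of the complete $h$-ary tree of depth $d$. A \emph{seed} is a vector $\xi\in\F_q^T$. For each seed, each node $w$ and each time $t\in\{0,\ldots,T\}$, we define a linear form $g^\xi_{t,w}$ in $z$, called a \emph{gate}. At time zero, $g^\xi_{0,w}\coloneqq z_w$ if $w$ is a leaf, and $g^\xi_{0,w}\coloneqq0$ otherwise. For $t\ge1$, the \emph{inputs} of $g^\xi_{t,w}$ are
\begin{itemize}
\item all earlier gates at the same node: $g^\xi_{t',w}$ with $0\le t'<t$;
\item the recent gates at its children: $g^\xi_{t',w'}$ with $w'$ a child of $w$ and $\max\{0,t-h\}\le t'<t$.
\end{itemize}
There are at most $T+h^2\le2T$ inputs. List them as $G_0,G_1,\ldots$ in an order that does not depend on $\xi$, and set
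\begin{equation}\label{eq:gate}
g^\xi_{t,w}\coloneqq G_0+\xi_tG_1+\xi_t^2G_2+\cdots.
\end{equation}
Note that $g^\xi_{t,w}$ depends on the seed only through $\xi_1,\ldots,\xi_t$. The \emph{fingerprint} is the linear map
\[
f_\xi\coloneqq\big(g^\xi_{1,\mathrm{root}},\ldots,g^\xi_{T,\mathrm{root}}\big):\F_q^n\to\F_q^T.
\]
There are $Q$ seeds and $Q$ possible fingerprint values.

The idea is to follow a nonzero coordinate of $z$ towards the root. In round $t$, unless $\xi_t$ is one of fewer than $2T$ roots of a polynomial, a nonzero value is either renewed at its node or passed to the parent. An unlucky round destroys no progress, because later rounds read all earlier ones. So $f_\xi(z)=0$ requires almost all rounds to be unlucky.

We now name the gates that this argument inspects. Fix a leaf $i$ and a set $A\subseteq[T]$, to be thought of as the lucky rounds. For $t\in[T]$, let $t^-$ be the largest element of $A\cup\{0\}$ below $t$. Set $w_0\coloneqq i$ and
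\begin{equation}\label{eq:trace}
w_t\coloneqq\begin{cases}\text{the parent of }w_{t^-}&\text{if }t-t^-\le h\text{ and }w_{t^-}\ne\mathrm{root},\\ w_{t^-}&\text{otherwise.}\end{cases}
\end{equation}
The \emph{trace} of $(\xi,i,A)$ is the list $g^\xi_{0,w_0},\ldots,g^\xi_{T,w_T}$. The node $w_t$ depends only on $i$ and $A\cap[t-1]$. In both cases of \eqref{eq:trace}, the gate $g^\xi_{t^-,w_{t^-}}$ is an input of $g^\xi_{t,w_t}$.

\subsection{Local systems}

A \emph{bundle} is one of the following lists of forms: a single coordinate $z_i$, a fingerprint $f_\xi$, the inputs of a gate, or a trace. A \emph{view} is the linear span of four bundles, not necessarily distinct. An \emph{outcome} on a view $V$ is a linear map $V\to\F_q$, that is, an assignment of values to the forms in $V$ that respects their linear relations.

By \eqref{eq:parameters}, there are at most $n+Q+2nTQ+2^TnQ\le Q^2$ bundles, each with at most $2T$ forms. So there are at most $Q^8$ views, each with at most $q^{8T}=Q^8$ outcomes.

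\begin{definition}[Local system]
A \emph{local system} $\mu$ assigns to every view $V$ a probability distribution $\mu_V$ on its outcomes, so that for any two views $V,V'$ the distributions $\mu_V$ and $\mu_{V'}$ have the same marginal on $V\cap V'$.
\end{definition}

If an event $E$ is stated in terms of forms lying in a common view, its probability $\mu(E)$ does not depend on the choice of that view. A local system need not come from a distribution on $\F_q^n$, so the rules of probability may only be used within one view at a time. The next two lemmas hold nevertheless. Here and below, $\E_\xi$ is the average over all seeds.

\begin{lemma}[Fingerprints detect nonzero coordinates]\label{lemma:distance}
For every local system $\mu$ and every leaf $i$,
\[
\E_\xi\,\mu(f_\xi=0,\ z_i\ne0)\le\delta\coloneqq nQ^{-1+5/K}.
\]
\end{lemma}

\begin{lemma}[Coordinates control fingerprints]\label{lemma:forward}
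For every local system $\mu$, all seeds $\xi,\xi'$ and every $u\in\F_q^T$,
\[
\mu(f_\xi=u,\ f_{\xi'}\ne0)\le n\sum_{i}\mu(f_\xi=u,\ z_i\ne0).
\]
\end{lemma}

\begin{remark}[Connections with earlier constructions]
Consistent local distributions underlie the Sherali--Adams hierarchy \cite{sherali-adams} and linear programming decoding \cite{feldman}. Compressing a table with one random field element per round is the mechanism of the sum-check protocol \cite{lund}. The requirement that a long path survive the loss of most rounds is borrowed from depth-robust graphs \cite{erdos}. A Reed--Solomon code would give fingerprints with a similar collision probability, but its analysis involves all $n$ coordinates at once. Each step of our analysis involves only $O(\log\ell)$ bits.
\end{remark}

\subsection{From formulas to cones}

Assign the variables of $\Phi$ to distinct leaves, and consider the following \emph{tests}: $z_i\in\{0,1\}$ for each leaf with a variable, $z_i=0$ for each other leaf, and each clause of $\Phi$. Every test reads at most three coordinates. We identify the satisfying assignments of $\Phi$ with the vectors $z\in\F_q^n$ that pass all tests. A local system is \emph{admissible} if it passes each test with probability one.

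An \emph{admissible system of mass $\tau\ge0$} is defined in the same way, except that each $\mu_V$ is a nonnegative measure of total mass $\tau$ and each test fails with measure zero. These are linear constraints on $(\tau,\mu)$. Their solutions are zero and the positive multiples of admissible systems.

Fix an integer $k\ge1$, and consider words $\sigma$ over the alphabet of the $Q^2$ pairs $(\xi,u)\in\F_q^T\times\F_q^T$. Let $Z$ be the polytope in the variables $y_\sigma$, for $|\sigma|\le k$, and $\mu^\sigma$, for $|\sigma|<k$, defined by $0\le y_\emptyset\le1$ and, for all $|\sigma|<k$,
\begin{equation}\label{eq:Z}
\mu^\sigma\text{ is an admissible system of mass }y_\sigma,\qquad y_{\sigma(\xi,u)}=\mu^\sigma(f_\xi=u)\quad\forall(\xi,u).
\end{equation}
Let $\Lambda$ be the diagonal matrix with entry $Q^{-k/2}$ on the coordinates $y_\sigma$ with $|\sigma|=k$, and $0$ elsewhere. This is a sequential form of the usual tensor power. The auxiliary variables $\mu^\sigma$ multiply the dimension by a factor that does not grow with $k$, so their effect on the exponent vanishes for large $k$.

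\begin{proposition}[Hard polytope]\label{prop:hard}
For fixed $K$ and $k$, the inequalities of $Z$ can be written down in time polynomial in $\ell$. We have $0\in Z\subseteq[0,1]^D$ with $Q^{2k}\le D<Q^{2k+15}$. With $\eta\coloneqq Q^{-1+6/K}$, the following hold.
\begin{enumerate}[(i)]
\item If $\Phi$ is satisfiable, then $\Lambda Z$ contains a unit vector $v$.
\item If $\Phi$ is unsatisfiable, then $R(\Lambda Z)\le\eta^{k/2}$.
\item If $\Phi$ has exactly one satisfying assignment and $k=1$, then every point of $\Lambda Z$ is within distance $\sqrt\eta$ of the segment $[0,v]$.
\end{enumerate}
\end{proposition}

The projection $\Lambda Z$ may have exponentially many facets. The last lemma replaces it by a nearby polytope with a short description, and then by a cone that satisfies the assumptions of Section~\ref{sec:problem}.

\begin{lemma}[Embedding]\label{lemma:embedding}
Given the inequalities of a rational polytope $Z$ with $0\in Z\subseteq[0,1]^D$, a nonnegative rational diagonal matrix $\Lambda$, and a rational $\zeta>0$, one can compute in polynomial time the inequalities of a polytope $P\subset\R^D$ that has $0$ in its interior and is within Hausdorff distance $\zeta$ of $\Lambda Z$. One can also compute a description \eqref{eq:cone} of
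\[
\C_P\coloneqq\{\tau(1,y):\tau\ge0,\ y\in P\}\subset\R^{D+1}.
\]
This cone has $e_1$ in its interior, and $\rho(e_1)=\arctan R(P)$.
\end{lemma}

\section{Further Discussions}\label{sec:discussion}

The two questions raised in the introduction have very different answers. A cost vector within a factor $2$ of the optimal worst-case regret is easy to find, and the incenter is one. The size of that regret is hard to estimate within any power of $p$ below $1/4$.

Some finer questions remain open. Theorem~\ref{theo:threshold} determines the exponent when $m$ is polynomial in $p$, but not the lower-order factors, and we do not know whether the logarithm in part (i) is needed. Theorem~\ref{theo:incenter} assumes $\mathrm{NP}\ne\mathrm{RP}$ because its reduction, although deterministic, starts from formulas with at most one satisfying assignment. We do not know whether $\mathrm{P}\ne\mathrm{NP}$ suffices there. Finally, our lower bounds concern worst-case datasets, and they leave room for better guarantees when the signals are random, as in \cite{fatemi}.

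\appendix

\section{Proofs}\label{app:proofs}

The proofs appear in the order of the statements. Those for Proposition~\ref{prop:LP} and for Section~\ref{sec:hard} do not use Theorems~\ref{theo:threshold} and~\ref{theo:incenter}.

\subsection{Proof of Theorem \ref{theo:threshold}}

\textbf{(Algorithm)} Proposition~\ref{prop:LP} gives the estimate of $R(P)$. After a translation we may assume $0\in P$, and then the diameter and the circumradius both lie in $[R(P)/2,2R(P)]$.

For a cone $\C$, find by linear programming a vector $\theta_0$ with $\inner{\theta_0}{c_j}\le-1$ for all $j$. Consider the polytope
\[
P\coloneqq\{y\in\R^p:\inner{y}{\theta_0}=0,\ \theta_0+y\in\C,\ \|y\|_\infty\le\|\theta_0\|_1\},
\]
which contains $0$ and has $m+2p+2$ inequalities. We claim that
\begin{equation}\label{eq:tan}
\min\{1,R(P)/\|\theta_0\|\}=\tan\big(\min\{\rho(\theta_0),\pi/4\}\big).
\end{equation}
For $y\in P$ we have $a(\theta_0,\theta_0+y)=\arctan(\|y\|/\|\theta_0\|)$, which gives ``$\le$''. Conversely, let $\tilde\theta\in\C$ attain $\rho(\theta_0)$. Since $-\theta_0\notin\C$, the segment from $\theta_0$ to $\tilde\theta$ avoids $0$. It therefore contains a vector at angle exactly $\min\{\rho(\theta_0),\pi/4\}$ from $\theta_0$. Rescale this vector to the form $\theta_0+y$ with $\inner{y}{\theta_0}=0$. Then $\|y\|\le\|\theta_0\|$, so $y\in P$, and \eqref{eq:tan} follows.

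The right-hand side of \eqref{eq:tan} lies between $\rho(\theta_0)/4$ and $4\rho(\theta_0)/\pi$. So Proposition~\ref{prop:LP} yields the required estimate of $\rho(\theta_0)$, and by \eqref{eq:two} also of $\alpha(\C)$. For any $\theta\ne0$, \eqref{eq:two} and the triangle inequality give
\[
\max\{a(\theta,\theta_0),\rho(\theta_0)/2\}\le\rho(\theta)\le a(\theta,\theta_0)+\rho(\theta_0).
\]
The sum on the right is thus a $3$-estimate of $\rho(\theta)$. Square roots and angles are needed only up to constant factors, so all steps take polynomial time.

\textbf{(Hardness)} Choose an even $K\ge4/\varepsilon$, so that $(K-6)/2>(2K+15)(1/4-\varepsilon)$. Apply Proposition~\ref{prop:hard} with $k=K$, and then Lemma~\ref{lemma:embedding} with $\zeta\coloneqq\eta^{K/2}=Q^{-(K-6)/2}$. The cone $\C_P$ has dimension $p=D+1$, with $\ell\le p\le Q^{2K+15}$. Its number of inequalities is polynomial in $\ell$, hence in $p$.

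Consider the five quantities $\rho(e_1)$, $\alpha(\C_P)$, $R(P)$, and the diameter and circumradius of $P$. If $\Phi$ is satisfiable, then $P$ contains $0$ and a point of norm at least $1-\zeta\ge1/2$. By \eqref{eq:two}, all five are at least $\frac12\arctan\frac12>\frac15$. If $\Phi$ is unsatisfiable, then $R(P)\le2\zeta$, and all five are at most $4\zeta$. By the choice of $K$, we have $4\zeta p^{1/4-\varepsilon}<1/5$ for large $\ell$. Comparing a $p^{1/4-\varepsilon}$-estimate with $1/5$ therefore decides 3-SAT. \qed

\subsection{Proof of Proposition \ref{prop:LP}}

For $y\in P$, the pair $(y,yy^\top)$ is feasible, which proves the lower bound. For the upper bound, let $(y,Y)$ be feasible and fix any $R>R(P)$. Put $\Sigma\coloneqq Y-yy^\top$ and $\beta_j\coloneqq b_j-\inner{A_j}{y}\ge0$. The product constraints read
\begin{equation}\label{eq:products}
\beta_i\beta_j+\inner{A_j}{\Sigma A_i}\ge0\qquad\forall i,j\in[m].
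\end{equation}
If $\beta_i>0$, then \eqref{eq:products} says that $y-\Sigma A_i/\beta_i\in P$. If $\beta_i=0$, it says that $-\Sigma A_i$ is a recession direction of $P$, so $\Sigma A_i=0$. As the diameter of $P$ is at most $2R$, in both cases
\begin{equation}\label{eq:short}
\|\Sigma A_i\|\le2R\beta_i.
\end{equation}

Let $\chi$ be uniform on $\{-1,1\}^p$ and let $L\coloneqq\sqrt{2\ln(13m)}$. By Hoeffding's inequality, a union bound and \eqref{eq:short}, with probability at least $12/13$,
\begin{equation}\label{eq:hoeffding}
\inner{A_i}{\Sigma\chi}=\inner{\Sigma A_i}{\chi}\le2RL\beta_i\qquad\forall i\in[m].
\end{equation}
Next, $\E\|\Sigma\chi\|^2=\|\Sigma\|_F^2$. Since $\E\inner{r}{\chi}^4\le3\|r\|^4$ for each row $r$ of $\Sigma$, the Cauchy--Schwarz inequality gives $\E\|\Sigma\chi\|^4\le3\|\Sigma\|_F^4$. By the Paley--Zygmund inequality, $\|\Sigma\chi\|^2\ge\|\Sigma\|_F^2/2$ with probability at least $1/12$.

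Some $\chi$ therefore has both properties. By \eqref{eq:hoeffding}, $y+\Sigma\chi/(2RL)\in P$, so $\|\Sigma\chi\|\le4R^2L$ and $\|\Sigma\|_F\le8R^2\sqrt{\ln(13m)}$. Hence
\[
\Tr(Y)=\|y\|^2+\Tr(\Sigma)\le R^2+\sqrt p\,\|\Sigma\|_F\le9\sqrt{p\ln(13m)}\,R^2.
\]
Letting $R$ decrease to $R(P)$ completes the proof. \qed

\subsection{Proof of Theorem \ref{theo:incenter}}

\textbf{(Guarantee)} Let $\bar\theta$ solve \eqref{eq:incenter}. It lies in $\C\setminus\{0\}$, so $\rho(\bar\theta)\le2\alpha(\C)$ by \eqref{eq:two}. For $\tilde\theta\in\C$ and $\tau\ge0$, the vector $\bar\theta+\tau\tilde\theta$ is feasible in \eqref{eq:incenter}. Optimality of $\bar\theta$ then forces $\inner{\bar\theta}{\tilde\theta}\ge0$, so $\rho(\bar\theta)\le\pi/2$.

\textbf{(Hardness)} We use the theorem of Valiant and Vazirani \cite{valiant} in the following form. If a randomized polynomial-time algorithm always rejects unsatisfiable 3-CNF formulas, and accepts those with exactly one satisfying assignment with probability at least $2/3$, then $\mathrm{NP}=\mathrm{RP}$.

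Let $\beta_0\coloneqq\min\{2\bar\alpha,\pi/2\}$, and assume without loss of generality that $\varepsilon<\beta_0$. Fix rational constants $\kappa,c>0$ such that
\[
\beta\coloneqq\arctan\kappa\in(\beta_0-\varepsilon/2,\ \beta_0),\qquad c\le\cos(\beta-\varepsilon/4)-\cos\beta.
\]
Given $\Phi$, take $Z$ and $\Lambda$ from Proposition~\ref{prop:hard} with $K=8$ and $k=1$. Apply Lemma~\ref{lemma:embedding} to $Z$ and $\kappa\Lambda$ with $\zeta=1/Q$. Both $\eta$ and $\omega\coloneqq\kappa\sqrt\eta+\zeta$ tend to zero as $\ell\to\infty$. Run the assumed algorithm on $\C_P$. We accept if and only if it returns, within its time bound, a nonzero vector $\theta=(\theta_1,\theta')\in\R\times\R^D$ with
\begin{equation}\label{eq:test}
\max_{y\in\Lambda Z}\inner{\theta'}{y}\ge c\|\theta\|.
\end{equation}
The left-hand side is the nonnegative value of a linear program over $Z$, so \eqref{eq:test} can be checked exactly by squaring.

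If $\Phi$ is unsatisfiable, the left-hand side is at most $\sqrt\eta\|\theta\|$. For large $\ell$ we therefore reject, whatever the algorithm returns.

Suppose that $\Phi$ has exactly one satisfying assignment. By Proposition~\ref{prop:hard}(iii), every point of $\{1\}\times P$ is within distance $\omega$ of a point $(1,\tau\kappa v)$ with $\tau\in[0,1]$. The latter has norm at least one, so the angle between them is at most $\arcsin\omega$. The points $(1,\tau\kappa v)$ lie in a planar sector of angle $\beta$. Using its bisector as a center, we get $\alpha(\C_P)\le\beta/2+\arcsin\omega\le\bar\alpha$ for large $\ell$.

With probability at least $2/3$, the output thus satisfies $\rho(\theta)\le\beta_0-\varepsilon$. Since $P$ contains a point within distance $\zeta$ of $\kappa v$, for large $\ell$ this gives
\[
a\big(\theta,(1,\kappa v)\big)\le\beta_0-\varepsilon+\arcsin\omega\le\beta-\varepsilon/4.
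\]
Equivalently, $\theta_1\cos\beta+\inner{\theta'}{v}\sin\beta\ge\|\theta\|\cos(\beta-\varepsilon/4)$. As $\theta_1\le\|\theta\|$ and $0<\sin\beta\le1$, we obtain $\inner{\theta'}{v}\ge c\|\theta\|$. Since $v\in\Lambda Z$, we accept. \qed

\subsection{Proof of Corollary \ref{coro:two}}

Write $\alpha=\alpha(\C)$, which is at most $\pi/2$. The bound on $\rho(\tin)$ is Theorem~\ref{theo:incenter}(i). The bound on $W(\tin)$ follows from $\sin2\alpha\le2\sin\alpha$ if $\alpha\le\pi/4$, and from $1\le2\sin\alpha$ otherwise.

Now let $1\le\gamma<2$, and choose $\bar\alpha\in(0,\pi/4)$ with $\gamma<2\cos\bar\alpha$. Suppose that $\alpha\le\bar\alpha$. Then $\rho(\theta)\le\gamma\rho(\tc)$ implies $\rho(\theta)\le\gamma\bar\alpha$, and $W(\theta)\le\gamma W(\tc)$ implies $\rho(\theta)\le\arcsin(\gamma\sin\bar\alpha)$. Both bounds are constants smaller than $2\bar\alpha$, so Theorem~\ref{theo:incenter}(ii) applies. \qed

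\subsection{Proof of Lemma \ref{lemma:distance}}

Fix the leaf $i$. For a seed $\xi$, a set $A\subseteq[T]$ and $0\le t\le T$, use the nodes \eqref{eq:trace} to define the event
\[
E_A^t:\qquad z_i\ne0,\quad\text{and for every }t'\in[t],\quad g^\xi_{t',w_{t'}}\ne0\iff t'\in A.
\]
It depends only on $A\cap[t]$ and $\xi_1,\ldots,\xi_t$, and it is stated in terms of one trace.

\textbf{(Splitting)} The node $w_t$ is determined by $A\cap[t-1]$. Hence $E_A^{t-1}$ is the disjoint union of $E^t_{A\cup\{t\}}$ and $E^t_{A\setminus\{t\}}$. These three events and the event $f_\xi=0$ all belong to the view spanned by $f_\xi$ and the trace of $(\xi,i,A)$. Applying this splitting for $t=1,\ldots,T$ gives
\begin{equation}\label{eq:split}
\mu(f_\xi=0,\ z_i\ne0)=\sum_{A\subseteq[T]}\mu(f_\xi=0,\ E_A^T).
\end{equation}

\textbf{(Many lucky rounds)} Suppose that $|A|\ge2d$. The gaps $t-t^-$ for $t\in A$ sum to at most $T$, so at most $T/h\le d$ of them exceed $h$. Thus at least $d$ of them are at most $h$. As $t$ runs through $A$, the node $w_t$ never moves down, and each such gap moves it up one level until it reaches the root. So $w_t=\mathrm{root}$ for $t=\max A$. Then $E_A^T$ implies $f_\xi\ne0$, and the term of $A$ in \eqref{eq:split} vanishes.

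\textbf{(Cost of an unlucky round)} Let $t\notin A$ and fix $\xi_1,\ldots,\xi_{t-1}$. Let $U$ be the span of the forms $g^\xi_{t',w_{t'}}$ with $0\le t'<t$ and of the inputs of $g^\xi_{t,w_t}$. This space does not depend on $\xi_t,\ldots,\xi_T$. It is contained in the view spanned by a trace and an input bundle. So $\mu$ induces a single distribution on the outcomes on $U$, and this distribution gives $\mu(E_A^{t-1})$ as well as $\mu(E_A^t)$ for every value of $\xi_t$.

Fix an outcome on $U$ for which $E_A^{t-1}$ holds. It gives a nonzero value to the input $g^\xi_{t^-,w_{t^-}}$. By \eqref{eq:gate}, the value of $g^\xi_{t,w_t}$ is then a nonzero polynomial in $\xi_t$ of degree less than $2T$, and $E_A^t$ requires $\xi_t$ to be a root. Averaging over outcomes,
\[
\E_{\xi_t}\,\mu(E_A^t)\le\frac{2T}{q}\,\mu(E_A^{t-1}).
\]
For $t\in A$ we use $\mu(E_A^t)\le\mu(E_A^{t-1})$. Averaging over $\xi_T,\xi_{T-1},\ldots,\xi_1$ in turn yields $\E_\xi\,\mu(E_A^T)\le(2T/q)^{T-|A|}$.

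\textbf{(Conclusion)} Only sets with $|A|<2d$ contribute to \eqref{eq:split}, and $2T/q\le2h^3/q\le1$. Therefore
\[
\E_\xi\,\mu(f_\xi=0,\ z_i\ne0)\le2^T\Big(\frac{2h^3}{q}\Big)^{T-2d}\le\frac{4^Th^{3T}q^{2d}}{Q}\le nQ^{-1+5/K},
\]
where the last step uses $4^T\le n$, $h^{3T}\le Q^{3/K}$ and $q^{2d}=Q^{2/K}$. \qed

\subsection{Proof of Lemma \ref{lemma:forward}}

Put $r_{t,w}\coloneqq\mu(f_\xi=u,\ g^{\xi'}_{t,w}\ne0)$. This is well defined, because a gate is zero, is a coordinate, or lies in the span of its inputs. Let $S_w$ be the sum of $\mu(f_\xi=u,\ z_i\ne0)$ over the leaves $i$ of the subtree rooted at $w$. We show by induction on $t$ that
\[
\sum_{t'=0}^tr_{t',w}\le3^tS_w\qquad\text{for every node }w.
\]
The case $t=0$ is immediate. For $t\ge1$, a gate can be nonzero only if one of its inputs is. A union bound in the view spanned by $f_\xi$ and these inputs gives
\[
r_{t,w}\le\sum_{t'<t}r_{t',w}+\sum_{w'\text{ child of }w}\ \sum_{t'<t}r_{t',w'}\le2\cdot3^{t-1}S_w,
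\]
which completes the induction. A union bound in the view spanned by $f_\xi$ and $f_{\xi'}$ now gives $\mu(f_\xi=u,\ f_{\xi'}\ne0)\le3^TS_{\mathrm{root}}$, and $3^T\le n$ by \eqref{eq:parameters}. \qed

\subsection{Proof of Proposition \ref{prop:hard}}

\textbf{(Size)} There are between $Q^{2k}$ and $2Q^{2k}$ variables $y_\sigma$. There are at most $2Q^{2k-2}$ systems $\mu^\sigma$, each with at most $Q^{16}$ variables. Hence $D\le4Q^{2k+14}<Q^{2k+15}$. The views, their pairwise intersections and their outcomes can be listed in polynomial time by linear algebra over $\F_q$. Zero is feasible, and by induction on $|\sigma|$ all variables lie in $[0,1]$.

\textbf{(Satisfiable formulas)} Let $z^\star$ be a satisfying assignment. Evaluating all forms at $z^\star$ gives an admissible system of point masses. Set $y_\sigma=1$ if every letter of $\sigma$ has the form $(\xi,f_\xi(z^\star))$, and $y_\sigma=0$ otherwise. Let $\mu^\sigma$ be $y_\sigma$ times that system. This point lies in $Z$, and exactly $Q^k$ words of length $k$ have $y_\sigma=1$. Its image $v$ under $\Lambda$ is a unit vector, which proves (i).

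\textbf{(Decoding)} Since restriction of outcomes is linear, the following operations turn a local system $\mu$ into a local system. The \emph{difference system} draws, in each view, two independent outcomes from $\mu_V$ and subtracts them. The \emph{shift by} $z^\circ\in\F_q^n$ subtracts from each outcome the evaluation at $z^\circ$.

Let $\mu$ be admissible, and write $\pi_{\xi,u}\coloneqq\mu(f_\xi=u)$. Sums over $u$ below are restricted to $\pi_{\xi,u}>0$. For such pairs, define
\[
\Delta_{\xi,u}\coloneqq\sum_i\Big(1-\sum_{b\in\F_q}\mu(z_i=b\mid f_\xi=u)^2\Big).
\]
In the difference system, the event ``$f_\xi=0$ and $z_i\ne0$'' means that the two outcomes agree on $f_\xi$ and disagree on $z_i$. Applying Lemma~\ref{lemma:distance} to that system and summing over $i$ gives
\begin{equation}\label{eq:Delta}
\E_\xi\sum_u\pi_{\xi,u}^2\Delta_{\xi,u}\le n\delta.
\end{equation}

Fix $(\xi,u)$, and let $z^\circ_i$ be a most likely value of $z_i$ given $f_\xi=u$. The largest entry of a probability vector is at least the sum of the squared entries, so
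\begin{equation}\label{eq:mode}
\sum_i\mu(z_i\ne z^\circ_i\mid f_\xi=u)\le\Delta_{\xi,u}.
\end{equation}
This has two consequences.
\begin{enumerate}[(a)]
\item \emph{If $\Delta_{\xi,u}<1$, then $z^\circ$ is a satisfying assignment.} Indeed, take any test and work in the view spanned by $f_\xi$ and the at most three coordinates that the test reads. By \eqref{eq:mode}, these coordinates all agree with $z^\circ$ with positive probability. The test is passed with probability one, so $z^\circ$ passes it.
\item \emph{If $\Delta_{\xi,u}<1/n$, then $u=f_\xi(z^\circ)$.} Indeed, apply Lemma~\ref{lemma:forward} to the shift of $\mu$ by $z^\circ$, with $\xi'=\xi$ and the value $u-f_\xi(z^\circ)$. Together with \eqref{eq:mode}, it gives $\mu(f_\xi=u,\ f_\xi\ne f_\xi(z^\circ))\le n\pi_{\xi,u}\Delta_{\xi,u}<\pi_{\xi,u}$. If $u\ne f_\xi(z^\circ)$, the left-hand side would equal $\pi_{\xi,u}$.
\end{enumerate}
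We also note that $2n^2\delta\le n^4Q^{-1+5/K}\le\eta$, by \eqref{eq:parameters}.

\textbf{(Unsatisfiable formulas)} By (a), $\Delta_{\xi,u}\ge1$ for all pairs. So \eqref{eq:Delta} gives $\sum_{\xi,u}\pi_{\xi,u}^2\le Q\eta$ for every admissible system. By homogeneity and \eqref{eq:Z}, every point of $Z$ satisfies
\[
\sum_{\xi,u}y_{\sigma(\xi,u)}^2\le Q\eta\,y_\sigma^2\qquad\text{for all }|\sigma|<k.
\]
By induction, $\sum_{|\sigma|=k}y_\sigma^2\le(Q\eta)^k$, which proves (ii).

\textbf{(Uniquely satisfiable formulas)} Let $z^\star$ be the only satisfying assignment, and let $k=1$. Apart from coordinates that are identically zero, a nonzero point of $\Lambda Z$ has the form $\tau\psi$, where $\tau\in(0,1]$ and $\psi=Q^{-1/2}(\pi_{\xi,u})_{\xi,u}$ for an admissible system $\mu$. It suffices to bound the distance from $\psi$ to $[0,v]$.

By (a) and (b), $\Delta_{\xi,u}\ge1/n$ whenever $u\ne f_\xi(z^\star)$. So \eqref{eq:Delta} gives
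\begin{equation}\label{eq:wrong}
\E_\xi\sum_{u\ne f_\xi(z^\star)}\pi_{\xi,u}^2\le n^2\delta.
\end{equation}
Let $\nu$ be the shift of $\mu$ by $z^\star$. Put $\pi_\xi\coloneqq\mu(f_\xi=f_\xi(z^\star))=\nu(f_\xi=0)$ and $\bar\pi\coloneqq\E_\xi\pi_\xi\in[0,1]$. By Lemma~\ref{lemma:forward}, for all seeds $\xi,\xi'$,
\[
(\pi_\xi-\pi_{\xi'})_+\le\nu(f_\xi=0,\ f_{\xi'}\ne0)\le n\sum_i\nu(f_\xi=0,\ z_i\ne0).
\]
By Lemma~\ref{lemma:distance}, the right-hand side has average at most $n^2\delta$. Since $\pi_\xi\in[0,1]$,
\begin{equation}\label{eq:variance}
\E_\xi(\pi_\xi-\bar\pi)^2=\E_{\xi,\xi'}(\pi_\xi-\pi_{\xi'})_+^2\le n^2\delta.
\end{equation}
Adding \eqref{eq:wrong} and \eqref{eq:variance} gives $\|\psi-\bar\pi v\|^2\le2n^2\delta\le\eta$, which proves (iii). \qed

\subsection{Proof of Lemma \ref{lemma:embedding}}

Write $Z=\{y:By\le b\}$, where $B$ is an integer matrix with entries of absolute value at most $M$. Since $0\in Z$, we have $b\ge0$. For $\lambda>0$, let $Z_\lambda\coloneqq\{y:By\le b+\lambda\mathbf{1}\}$. This set contains $Z$ and has $0$ in its interior.

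We use the following sensitivity bound \cite[Theorem 10.5, with zero objective]{schrijver}. Suppose that the inverses of all nonsingular square submatrices of $B$ have entries of absolute value at most $\Gamma$, and that $By\le b$ is feasible. Then every solution of $By\le b'$ is within $\ell_\infty$-distance $D\Gamma\|b-b'\|_\infty$ of a solution of $By\le b$. By Cramer's rule we may take $\Gamma=D!\,M^D$. So every point of $Z_\lambda$ is within Euclidean distance $H\lambda$ of $Z$, where $H\coloneqq D^2\Gamma$.

Let $\Lambda'\coloneqq\Lambda+\lambda I$ and $P\coloneqq\Lambda'Z_\lambda$. If $y'\in Z_\lambda$ and $y\in Z$ are within distance $H\lambda$, then
\[
\|\Lambda'y'-\Lambda y\|\le(\|\Lambda\|+\lambda)H\lambda+\lambda\sqrt D.
\]
The right-hand side is at most $\zeta$ for a rational $\lambda$ of polynomial bit length, and this bounds the Hausdorff distance. As $\Lambda'$ is invertible, $P=\{y:B(\Lambda')^{-1}y\le b+\lambda\mathbf{1}\}$ and $0\in\interior(P)$. As $P$ is bounded,
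\[
\C_P=\{(\theta_1,\theta'):\theta_1\ge0,\ B(\Lambda')^{-1}\theta'\le\theta_1(b+\lambda\mathbf{1})\}.
\]
All these inequalities are strict at $e_1$. Finally, $a(e_1,(1,y))=\arctan\|y\|$, so $\rho(e_1)=\arctan R(P)$. \qed

\end{document}
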